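\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Ga}{\GG_a}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat{h}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\assign}{\mathrel{:=}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

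\begin{document}

\title{The Bogomolov conjecture for Anderson $t$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove the Bogomolov conjecture for every abelian $t$-module of
  generic characteristic over a global function field, with no
  assumption of purity or uniformizability.  The small points of a
  subvariety lie on boundedly many cosets of subgroups with dense
  torsion, and our bounds are polynomial in the degree of the
  subvariety and independent of its height.  For pure $t$-modules we
  bound the height and the number of isolated small points, optimally
  up to logarithmic factors.  We apply these results to algebraic
  families of extensions of a Drinfeld module by the Carlitz module.
\end{abstract}

\maketitle

\section{Introduction and statement of results} \label{S:intro}

This paper concerns points of small height on subvarieties of
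$t$-modules.  We prove for all abelian $t$-modules the analogue of the
theorem of Ullmo and Zhang on abelian varieties, in a quantitative
form that depends on the subvariety only through its degree.

Let $X$ be a closed subvariety of an abelian variety over
$\overline{\QQ}$.  The Bogomolov conjecture, proved by E.~Ullmo
\cite{ull} and S.-W.~Zhang \cite{zha}, says that the points of $X$ of
sufficiently small N\'eron-Tate height lie on finitely many torsion
translates of abelian subvarieties contained in $X$.  Restricted to
points of height zero, this is the Manin-Mumford conjecture.  S.~David
and P.~Philippon extended the theorem to semi-abelian varieties
\cite{dp00}, and for abelian varieties they gave bounds polynomial in
the degree of $X$ \cite{dp02}.  Bounds that are optimal up to
logarithms were found for tori by F.~Amoroso, David, and E.~Viada
\cite{ad}, \cite{av}, and for abelian varieties, under a hypothesis on
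ordinary primes, by A.~Galateau \cite{gal}.

Drinfeld modules by themselves are too few to play the role of abelian
and semi-abelian varieties.  By the Weil-Barsotti formula of
M.~Papanikolas and N.~Ramachandran \cite{pr}, the dual of a Drinfeld
module $E$ of rank $r \geq 2$ is the group $\Ext^1_0(E,C)$ of
extensions by the Carlitz module that split on tangent spaces, and
this is a $t$-module of dimension $r-1$.  The extensions themselves,
which correspond to semi-abelian varieties, are not even pure.  We
therefore work with arbitrary abelian $t$-modules in the sense of
G.~Anderson \cite{and}.

\begin{notation}
  Let $q$ be a power of a prime $p$, let $K \assign \FF_q(\theta)$,
  and let $\Kb$ be an algebraic closure of $K$.  Varieties are reduced
  and are identified with their $\Kb$-points.  A closed subvariety of
  affine space is \emph{defined in degree $\delta$}, where $\delta
  \geq 1$, if it is the zero set of polynomials of degree at most
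  $\delta$.  We write $h$ for the absolute logarithmic Weil height on
  affine space.

  Let $E = (\Ga^d,\Phi)$ be a $t$-module over $\Kb$.  Thus $\Phi\colon
  \FF_q[t] \to \Mat_d(\Kb\{\tau\})$ is an $\FF_q$-algebra homomorphism,
  and the linear part $d\Phi(t)$ is the sum of $\theta I_d$ and a
  nilpotent matrix.  One calls $E$ \emph{abelian} if its module of
  $\FF_q$-linear maps to $\Ga$ is finitely generated over $\Kb[t]$.  A
  \emph{special subgroup} of $E$ is a connected closed subgroup,
  possibly zero, in which the torsion points are Zariski dense.  A
  \emph{torsion coset} is a translate of a special subgroup by a
  torsion point.

  In general $\Phi(t)$ is not polarized, so we measure smallness by
  means of the sets
\[
  E(n,b) \assign \{ P \in E : h(\Phi(t^n)P) \leq b \},
\]
  with $b$ fixed and $n$ large.  If $b$ is large enough, each of these
  sets contains all torsion points (Lemma~\ref{L:heights}).

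  If $E$ is pure, a theorem of Y.-T.~Chen and A.~Maurischat
  \cite[Thm.~2]{cm} provides coordinates in which some $\Phi(t^u)$ has
  invertible leading coefficient.  We always use such coordinates, and
  we let $\lambda$ be the degree of $\Phi(t^u)$ as a polynomial map.
  The canonical height $\hh(P) \assign \lim_j \lambda^{-j}
  h(\Phi(t^{uj})P)$ of L.~Denis \cite{den2} differs from $h$ by a
  bounded function.  In this case the sets $E(n,b)$ express the usual
  condition that $\hh$ be small.
\end{notation}

Our analogue of the theorem of Ullmo and Zhang reads as follows.

\begin{theorem} \label{T:Bog}
  Let $E$ be an abelian $t$-module over $\Kb$, let $X \subseteq E$ be
  a closed subvariety, and let $b > 0$.  There are finitely many
  torsion cosets contained in $X$ whose union contains $X \cap E(n,b)$
  for all sufficiently large $n$.
\end{theorem}

Denis \cite{den1} proposed the Manin-Mumford conjecture in this
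setting, and T.~Scanlon \cite{sca} proved it for powers of a Drinfeld
module.  V.~Bosser \cite{bos} studied normalized heights of
subvarieties of products of Drinfeld modules.  D.~Ghioca \cite{ghi}
stated the Bogomolov conjecture for Drinfeld modules and derived it
from conjectural equidistribution statements.  For $t$-modules the
closest earlier result is that of F.~M.~Saettone \cite{sae}, following
his work with G.~Binyamini and D.~Novikov \cite{bns}.  He proved the
Manin-Mumford conjecture, in the form proposed by L.~Demangos
\cite{dem}, for pure uniformizable modules.  For such modules his
theorem identifies the special subgroups: they are the connected
subgroups stable under all $\Phi(a)$ with $d\Phi(a)$ scalar.  This
description fails without purity \cite[Ex.~3.5]{bns}, which is the
reason for our definition.

Theorem~\ref{T:Bog} passes from torsion points to small points, and it
dispenses with both purity and uniformizability.  Its proof also gives
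bounds that involve neither the height of $X$ nor its field of
definition.

\begin{theorem} \label{T:poly}
  Let $E$ be an abelian $t$-module over $\Kb$, and let $b > 0$.  There
  is a constant $c = c(E,b)$ with the following property.  If $X
  \subseteq E$ is defined in degree $\delta$, then
\[
  X \cap \bigcup_{n \geq c \log 2\delta} E(n,b)
\]
  is covered by at most $(2\delta)^c$ translates of special subgroups,
  each contained in $X$.
\end{theorem}

For pure $t$-modules we find the correct exponents.  Let $X^{\circ}$
be the complement in $X$ of all translates of non-zero special
subgroups that are contained in $X$.

\begin{theorem} \label{T:sharp}
  Let $E$ be a pure $t$-module of dimension $d$ over $\Kb$.  There is
  a constant $c = c(E)$ such that, for every $X \subseteq E$ defined
  in degree $\delta$,
\[
  \# \left\{ P \in X^{\circ} : \hh(P) \leq
  \frac{1}{\delta (\log 3\delta)^{c}} \right\}
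  \leq \delta^d (\log 3\delta)^c.
\]
\end{theorem}

Neither power of $\delta$ can be improved (Example~\ref{Ex:sharp}).
Theorem~\ref{T:sharp} is the counterpart of the bounds of \cite{av}
for tori.  It requires neither complex multiplication nor ordinary
reduction.  For the extension groups computed in \cite{pr}, it takes a
particularly simple form.

\begin{corollary} \label{C:Ext}
  Let $F$ be either $\Ext^1_0(E,C)$, with $E$ a Drinfeld module of
  rank $d+1 \geq 2$ over $\Kb$, or $\Ext^1_0(C^{\otimes m},
  C^{\otimes(m+d)})$, with $p \nmid d$.  There is a constant $c =
  c(F)$ such that every proper closed subvariety of $F$ defined in
  degree $\delta$ contains at most $\delta^d (\log 3\delta)^c$
  extension classes of canonical height at most $\delta^{-1}(\log
  3\delta)^{-c}$.  In particular, at most that many of its members
  split after pull-back by a non-zero element of $\FF_q[t]$.
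\end{corollary}

Like the work of E.~Dobrowolski \cite{dob} and its descendants
\cite{ad}, \cite{den2}, \cite{gal}, our proof starts from a congruence
between an isogeny and a power of Frobenius.  We combine it with a
determinant estimate of the kind used by D.~R.~Heath-Brown \cite{hb}.
Two further points make it work for all $t$-modules.  First, monomials
in a basis of the $t$-motive give a filtration of the coordinate ring
that takes the place of a polarization.  Second, in characteristic $p$
the congruence approximates these monomials by actual $Q$-th powers,
where $Q$ is a large power of $p$.  The $Q$-th powers have index at
least $Q$ in the function field of any variety of positive dimension,
so the approximations span a small space, and an interpolation
determinant is forced to vanish.

The paper is arranged as follows.  In \S\ref{S:heights} we set up the
heights and the filtration.  The determinant estimate is proved in
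\S\ref{S:det}.  We deduce Theorems~\ref{T:poly} and~\ref{T:sharp} in
\S\ref{S:small} and Theorem~\ref{T:Bog} in \S\ref{S:cosets}.  In
\S\ref{S:ext} we prove Corollary~\ref{C:Ext} and discuss the scope of
the results.

\section{Heights and reduced monomials} \label{S:heights}

In this section we collect the facts about an abelian $t$-module $E =
(\Ga^d,\Phi)$ that will be used later.  The letter $c$ denotes
positive constants, not always the same, that depend only on $E$ and,
where it occurs, on $b$.

The additive polynomials on $E$ are sums of $p^i$-th powers of
$\FF_q$-linear ones, with $p^i < q$.  Hence $E$ is still abelian as an
$\FF_p[t]$-module.  It has the same torsion points, and heights change
only by a constant factor.  \emph{Until \S\ref{S:ext} we therefore
  assume that $q = p$}, and we put $A \assign \FF_p[t]$.

The degree of a variety is the sum of the degrees of its irreducible
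components.  We use B\'ezout's inequality and its usual consequences
\cite{hei}.  A variety in $\Ga^d$ defined in degree $\delta$ has
degree at most $\delta^d$; a variety of degree $\delta$ is defined in
degree $\delta$; and linear projections do not increase degrees.

Let $M = M(E) = \Kb\{\tau\}^d$ be the module of additive polynomials
in the coordinates $x_1, \dots, x_d$, with $tf \assign f \circ
\Phi(t)$.  Since $\Kb\{\tau\}$ is left and right Euclidean, matrices
over it can be diagonalized (see D.~Goss \cite[Chs.~1, 5]{goss}).  It
follows that a connected closed subgroup of $\Ga^d$ becomes a
coordinate subspace after an additive automorphism.  It also follows
that a $\Kb\{\tau\}$-submodule of $M$ with zero set $B$ has finite
codimension in the space of additive polynomials vanishing on the
identity component $B^0$.

For $0 \neq a \in A$, the map $\Phi(a)$ is \'etale and hence
surjective, so $M$ is free over $\Kb[t]$.  Fix a basis $m_1, \dots,
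m_r$.  The elements $m_{ij} \assign t^i m_j$, with $i \geq 0$, form a
$\Kb$-basis of $M$, and we let $M_n$ be the span of those with $i <
n$.  Choose $\ell \geq 1$ such that all $x_l$ and all $m_j^p$ lie in
$M_{\ell+1}$.  Then
\begin{equation} \label{E:carry}
  m_{ij}^p \in \sum_{i \leq i' \leq i+\ell}\, \sum_{j'} \Kb\, m_{i'j'},
\end{equation}
with coefficients that depend only on $i'-i$, $j$, and $j'$.

Let $L/K$ be a finite extension containing the coefficients of
$\Phi(t)$ and of the $m_j$, as well as the coordinates of the $x_l$
and the $m_j^p$ in the basis $(m_{ij})$.  A finite place of an
extension of $L$ is \emph{good} if all of these are integral at it.  A
prime $\pp \in A$ is good if all places above $\pp(\theta)$ are good.
This excludes finitely many primes.  Absolute values $|\cdot|_v$
extend the usual ones on $K$.  The symbol $\sum_v$ denotes a sum over
the places of a sufficiently large finite extension $L'$, with weights
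$[L'_v:K_v]/[L':K]$.  For $P \in E$ we put
\[
  \|P\|_{n,v} \assign \max \{ 1, |m_{ij}(P)|_v : i < n \}, \qquad
  h_n(P) \assign \sum_v \log \|P\|_{n,v}.
\]
Both quantities are non-decreasing in $n$.

\begin{lemma} \label{L:heights}
Let $P \in E$.
\begin{enumerate}
\item[(a)] For all $n$, we have $h_n(P) \leq c\,(1 + h(\Phi(t^n)P))$.
\item[(b)] If $P$ is torsion, then $P$ is integral at all good places,
  $h(P) \leq c$, and $h_n(P) \leq c$ for all $n$.
\item[(c)] If $h_n(P) = O(n)$ as $n \to \infty$, then $P$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:carry} there are constants $c_v \geq 1$, equal to $1$ at
good places, such that
\begin{equation} \label{E:growth}
  \|P\|_{n,v}^p \leq c_v \|P\|_{n+\ell,v}
  = c_v \max \bigl\{ \|P\|_{n,v},\, \|\Phi(t^n)P\|_{\ell,v} \bigr\}.
\end{equation}
Thus $\|P\|_{n,v} \leq \max\{c_v, \|\Phi(t^n)P\|_{\ell,v}\}$, which
gives (a).  If $P$ is torsion, then $\|P\|_{n,v}$ is constant for large
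$n$, so it is at most $c_v$.  As the $x_l$ lie in $M_{\ell+1}$, this
gives (b).  Finally, \eqref{E:growth} implies $h_{n+\ell}(P) \geq p\,
h_n(P) - c$, so $h_n(P)$ either is bounded or grows exponentially.  If
it is bounded, the points $\Phi(t^n)P$ have bounded height and lie in
one global field.  Two of them then coincide, and (c) follows.
\end{proof}

A \emph{reduced monomial of level $n$} is a product $\prod_{i<n}
\prod_j m_{ij}^{e_{ij}}$ with $0 \leq e_{ij} < p$.  It has at most
$(p-1)rn$ factors, although its degree may be exponential in $n$.  Let
$F_n \subseteq \Kb[x_1, \dots, x_d]$ be the span of these monomials.

\begin{lemma} \label{L:filt}
  There are constants $\gamma, c_0 > 0$ such that the following hold
  for all $D \geq 1$, with $n = n(D) \assign \lceil \gamma \log_p D +
  c_0 \rceil$.
\begin{enumerate}
\item[(a)] Every polynomial of degree at most $D$ lies in $F_n$.
\item[(b)] For every closed $W \subseteq E$, we have $\dim (F_n F_n|_W)
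  \leq c \dim (F_n|_W)$.
\item[(c)] If $v$ is good, then $|x_l(P)|_v^D \leq \|P\|_{n,v}$ for all
  $l$ and $P$.
\item[(d)] The elements of $F_n$ have degree at most $(2D)^c$.
\end{enumerate}
If $E$ is pure, one can take $\gamma = u/\log_p \lambda$, and the
elements of $F_n$ then have degree at most $cD$.
\end{lemma}

\begin{proof}
We first note that
\begin{equation} \label{E:compare}
  x_l^{p^s} \in M_{\lceil \gamma s + c \rceil}, \qquad
  \deg m_{ij} \leq c\, p^{\gamma' i},
\end{equation}
with $\gamma = \ell$ and $\gamma' = \deg_\tau \Phi(t)$.  If $E$ is
pure, the entries of the maps $\tau^s \Phi(t^{uj})$, with $p^s <
\lambda$ and $j \geq 0$, form a basis of $M$ compatible with the
filtration by degree, because their leading coefficients are
invertible.  In that case \eqref{E:compare} holds with $\gamma =
1/\gamma' = u/\log_p \lambda$.

Put $\kappa \assign p^{1/\ell}$.  Give $m_{ij}$ the weight $\kappa^i$,
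and give a product the sum of the weights of its factors.  Rewriting a
product by means of \eqref{E:carry} lowers the number of factors and
does not raise the weight.  Hence every product of weight less than
$\kappa^n$ lies in $F_n$.

A monomial of degree at most $D$ in the $x_l$ is a product of factors
$x_l^{p^s}$, with at most $(p-1)d$ of them for each $s \leq \log_p D$.
By \eqref{E:compare} it is a linear combination of products of weight
at most $c\,\kappa^{\gamma \log_p D}$.  This proves (a) if $c_0$ is
large.

A reduced monomial of level $n$ has weight at most $c\,\kappa^n$, so
$F_nF_n \subseteq F_{n+c'}$ for some fixed integer $c'$.  The space
$F_{n+c'}$ is a sum of $p^{rc'}$ spaces of the form $\omega F_n$, and
(b) follows.

By \eqref{E:carry}, the coordinates of $x_l^{p^s}$ in the basis
$(m_{ij})$ are integral at good places.  Taking $s = \lceil \log_p D
\rceil$ in \eqref{E:compare}, we obtain (c).  Lastly, the elements of
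$F_n$ have degree at most $c\,p^{\gamma' n}$, which gives the remaining
assertions.
\end{proof}

\begin{lemma} \label{L:Frob}
  Let $\pp$ be a good prime of degree $k$, and write $\Phi(\pp^d) =
  \sum_j \psi_j \tau^j$.  If $j < k$ and $v \mid \pp$, then the
  entries of $\psi_j$ have absolute value at most $p^{-k/[L:K]}$ at
  $v$.
\end{lemma}

\begin{proof}
  Reduce modulo $v$.  The matrix $\pp(d\Phi(t))$ becomes nilpotent, so
  $\psi_0$ reduces to zero.  If $\psi_j$ is the first coefficient with
  non-zero reduction, then commutation with $\Phi(t)$ gives $\psi_j\,
  d\Phi(t)^{(j)} \equiv d\Phi(t)\, \psi_j$, where the superscript
  raises entries to the power $p^j$.  Comparing eigenvalues, we find
  that $\theta^{p^j} \equiv \theta$, so $k$ divides $j$.  The bound
  follows because the entries lie in $L$.
\end{proof}

\begin{lemma} \label{L:dense}
  Let $H$ be a group isomorphic to a power of $\Ga$, and let $\varpi$
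  be an endomorphism of $H$ such that $M(H)$ is finitely generated over
  $\Kb[\varpi]$.  As $g$ runs through any infinite set of monic
  irreducible polynomials over $\FF_p$, the kernels of the maps
  $g(\varpi)$ generate a dense subgroup of $H$.  In particular, the
  torsion points of an abelian $t$-module are dense.
\end{lemma}

\begin{proof}
  Let $H_1$ be the closure of this subgroup, and put $G \assign
  H/H_1^0$.  Choose $g$ in the given set such that $g(\varpi)$ is
  \'etale on $H_1^0$ and on $G$, and injective on the finite group
  $H_1/H_1^0$.  Since $g(\varpi)$ is surjective on $H_1^0$, its kernel
  on $G$ is the image of its kernel on $H$.  This image lies in
  $H_1/H_1^0$ and so is trivial.  Thus $g(\varpi)$ is an automorphism
  of $G$, and $M(G) = g(\varpi)M(G)$.  As $M(G) \subseteq M(H)$ is
  finitely generated over $\Kb[\varpi]$, it has finite dimension over
  $\Kb$.  Hence $G = 0$.
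\end{proof}

\section{Frobenius and interpolation determinants} \label{S:det}

In this section we prove the estimate on which all three theorems
rest.  We are given a number $\delta \geq 1$, an irreducible closed
subvariety $V \subseteq E$, and a closed subgroup $B \subseteq E$ of
codimension $e$, such that
\[
  V + B = V, \qquad \dim B < \dim V.
\]
The group $B$ need not be connected or stable under $\Phi(t)$.  We are
also given additive polynomials $z_1, \dots, z_d$ of degree at most
$\delta$, with linearly independent linear parts, such that $z_1,
\dots, z_e$ vanish on $B$.  Write $z = (z_1, \dots, z_d)$ as $\sum_j
Z_j \tau^j$.  Let $\beta_v \geq 0$ be the least number such that all
entries of the $Z_j$ and of $Z_0^{-1}$ have absolute value at most
$\exp(\beta_v)$ at $v$.  For Theorem~\ref{T:sharp} only the case $B =
0$, $z = x$, $\beta_v = 0$ is needed.

\begin{proposition} \label{P:det}
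  For each $b > 0$ there are constants $c_1$ and $c_2$, depending only
  on $E$ and $b$, with the following property.  Let $\pp$ be a good
  prime of degree $k$, let $\psi \assign \Phi(\pp^d)$, and let $Q$ be
  a power of $p$.  Suppose that
\begin{enumerate}
\item[(i)] for each $\xi \in \ker \psi$ not in $B$, some polynomial of
  degree at most $\delta$ vanishes on $V + \xi$ but not on $V$;
\item[(ii)] $c_1 (k + \log \delta)^d \leq Q \leq p^k$;
\item[(iii)] $Q^2 \sum_{v \mid \pp} \beta_v \leq 1$.
\end{enumerate}
Put $D \assign p^{c_2 k}\delta$ and $n \assign n(D)$.  Then there is
an $f \in F_n$ such that $f \circ \psi$ vanishes at all $P \in V$ with
$h_{n+dk}(P) \leq b$, but does not vanish identically on $V$.
\end{proposition}

We begin by fixing the constants.  Let $G \assign \ker \psi$.  Both
$\#G$ and $\deg \psi$ are at most $p^{ck}$, so we can choose $c_2$ such
that
\begin{equation} \label{E:D}
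  (\deg \psi)^{d-1} \bigl( (\#G)^2 + p^{3k} \bigr) \delta \leq D.
\end{equation}
Put $\nu \assign (p-1)rn$, and let $T$ be the least integer with
\begin{equation} \label{E:T}
  T \log p > 2\,[L:K]\,(b+4)\,\nu.
\end{equation}
Then $\nu$ and $T$ are at most $c\,(k + \log\delta)$.  Let $c_3$ be
the constant of Lemma~\ref{L:filt}(b).  We choose $c_1$ so large that
(ii) implies
\begin{equation} \label{E:Q}
  Q \geq \max \{ 2\nu,\ 2T,\ 2c_3 T^d \}.
\end{equation}

Next we split off from $\psi$ a part that is small above $\pp$.  Write
$Q = p^{k_0}$ and $\varepsilon \assign p^{-k/[L:K]}$.  The matrix $z$
has an inverse $\sum_j Y_j \tau^j$ in twisted power series, given by
\[
  Y_0 = Z_0^{-1}, \qquad
  Y_j = -Z_0^{-1} \sum_{i=1}^{j} Z_i Y_{j-i}^{(i)}.
\]
By induction, the entries of $Y_j$ have absolute value at most
$\exp((3p^j-2)\beta_v)$.  Let $\Psi$ be the sum of the terms of $\psi
z^{-1}$ of $\tau$-degree less than $k_0$.  By Lemma~\ref{L:Frob}, the
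coefficients of $\Psi$ have absolute value at most $\varepsilon
\exp(3Q\beta_v)$ at each $v \mid \pp$.  Put
\[
  \chi = (\chi_1, \dots, \chi_d) \assign
  \Psi(z_1, \dots, z_e, 0, \dots, 0).
\]
Since $\psi \equiv \Psi z$ modulo $\tau^{k_0}$, the entries of $\psi -
\chi$ lie in the ring
\[
  \mathcal{S} \assign \Kb[x_1^Q, \dots, x_d^Q, z_{e+1}, \dots, z_d].
\]

Let $m$ be one of the $m_{ij}$ with $i < n$.  Write $m = m' + m''$,
where $m'$ consists of the terms of degree less than $T$.  Regard $m''
\circ \chi$ as an additive polynomial in $z_1, \dots, z_e$, and let
$\zeta_m$ be the sum of its terms of degree less than $Q$ in these
variables.  Define $y_m$ by
\begin{equation} \label{E:split}
  m \circ \psi = y_m + m' \circ \chi + \zeta_m.
\end{equation}
Then $y_m = m \circ (\psi - \chi) + (m'' \circ \chi - \zeta_m)$ lies in
$\mathcal{S}$.

For a reduced monomial $\omega$ of level $n$, let $\omega(y)$ be the
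result of replacing each factor $m$ by $y_m$.  Let $\mathcal{Y}
\subseteq \Kb[V]$ be the span of the restrictions of these
polynomials, and put
\[
  \mu \assign \dim (\psi^*F_n|_V) \geq 1.
\]

\begin{lemma} \label{L:rank}
We have $Q \dim \mathcal{Y} \leq c_3\, \mu$.
\end{lemma}

\begin{proof}
  The tangent space of $V$ at a smooth point strictly contains $\Lie
  B$, which is the common kernel of $dz_1, \dots, dz_e$.  After
  renumbering $z_1, \dots, z_e$, we may therefore assume that $dz_1,
  dz_{e+1}, \dots, dz_d$ are linearly independent on $V$.  The
  functions $z_1, z_{e+1}, \dots, z_d$ are then part of a $p$-basis of
  $\Kb(V)$, so the monomials in them with all exponents less than $Q$
  are linearly independent over $\Kb(V)^Q$.  Now $\mathcal{Y}$ lies in
  $\Kb(V)^Q[z_{e+1}, \dots, z_d]$.  Hence the sum
\[
  \mathcal{Y}' \assign \mathcal{Y} + z_1 \mathcal{Y} + \dots +
  z_1^{Q-1} \mathcal{Y}
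\]
is direct, and we must show that $\dim \mathcal{Y}' \leq c_3\,\mu$.

By \eqref{E:split}, $y_m - m \circ \psi$ is a polynomial of degree less
than $TQ$ in $z_1, \dots, z_e$.  Also $\nu TQ + Q \leq Q^3$ by
\eqref{E:Q}.  Consequently
\[
  \mathcal{Y}' \subseteq (\psi^*F_n \cdot \mathcal{P})|_V,
\]
where $\mathcal{P}$ is the space of $B$-invariant polynomials of degree
at most $Q^3\delta$ in $x$.

Let $G_0 \assign G \cap B$.  Let $\eta_0$ be the product of the
polynomials provided by (i), and put $\eta(x) \assign \prod_{\xi \in
  G_0} \eta_0(x+\xi)$.  Then $\eta$ is $G_0$-invariant and has degree
at most $(\#G)^2\delta$.  It vanishes on $V + \xi$ for all $\xi \in G
\setminus G_0$, but not on $V$.  For $g \in \mathcal{P}$, the
polynomial
\[
  \sum_{\xi \in G/G_0} (\eta g)(x + \xi)
\]
agrees with $\eta g$ on $V$.  It is $G$-invariant, and $\psi$ is an
\'etale isogeny, so it equals $g^{\sharp} \circ \psi$ for some
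polynomial $g^{\sharp}$.

For any non-zero polynomial $f$ we have $\deg f \leq (\deg \psi)^{d-1}
\deg (f \circ \psi)$.  Indeed, it suffices to treat irreducible $f$,
and then we apply B\'ezout's inequality to the inverse images of
$\{f=0\}$ and of a general line.  Thus $\deg g^{\sharp} \leq D$ by
\eqref{E:D}, and $g^{\sharp} \in F_n$ by Lemma~\ref{L:filt}(a).  It
follows that multiplication by $\eta$ embeds $\mathcal{Y}'$ in
$\psi^*(F_nF_n)|_V$.  We conclude by Lemma~\ref{L:filt}(b), applied to
$\psi(V)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:det}]
  Let $\omega$ be a reduced monomial of level $n$.  Expand $\omega
  \circ \psi$ by applying \eqref{E:split} to each factor, writing $m'
  \circ \chi$ as a linear combination of powers $\chi_l^{p^s}$ with
  $p^s < T$.  Let $\omega^{\flat}$ be the sum of the resulting terms
  that contain no $\zeta_m$ and have total degree less than $T$ in
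  $\chi_1, \dots, \chi_d$.  On $V$, all the $\omega^{\flat}$ lie in the
  space $\sum_{|\alpha| < T} \chi^{\alpha} \mathcal{Y}$.  By
  Lemma~\ref{L:rank} and \eqref{E:Q}, its dimension is at most
\begin{equation} \label{E:half}
  T^d \dim \mathcal{Y} \leq \mu/2.
\end{equation}

We estimate these functions at a point $P$.  Each $m \circ \psi$ is an
$\FF_p$-linear combination of the $m_{ij}$ with $i < n+dk$, so at every
place
\begin{equation} \label{E:trivial}
  |m(\psi P)|_v \leq \|P\|_{n+dk,v}, \qquad
  |\omega(\psi P)|_v \leq \|P\|_{n+dk,v}^{\nu}.
\end{equation}
Now let $v \mid \pp$, and put
\[
  R \assign \max_l \{1, |x_l(P)|_v\}, \qquad
  \rho_v(P) \assign \exp(4Q^2\beta_v)\, \|P\|_{n+dk,v}.
\]
We have $|z_l(P)|_v \leq \exp(\beta_v) R^{\delta}$.  Hence each term of
$\chi_l$, as a polynomial in $z$, has absolute value at most
$\varepsilon \exp(4Q\beta_v) R^{Q\delta}$ at $P$.  Since $Q^2\delta
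\leq D$, Lemma~\ref{L:filt}(c) shows that for $p^s \leq Q$ the $p^s$-th
power of such a term has absolute value at most $\varepsilon^{p^s}
\rho_v(P)$.  The coefficients of $m$ are $v$-integral, and $\zeta_m$
involves only such powers with $T \leq p^s < Q$.  Therefore
\[
  |\chi_l(P)|_v^{p^s} \leq \varepsilon^{p^s} \rho_v(P) \quad (p^s < T),
  \qquad |\zeta_m(P)|_v \leq \varepsilon^T \rho_v(P),
\]
and $|y_m(P)|_v \leq \rho_v(P)$ by \eqref{E:split}.  As $\omega$ has at
most $\nu$ factors, we obtain
\begin{equation} \label{E:approx}
  |\omega^{\flat}(P)|_v \leq \rho_v(P)^{\nu}, \qquad
  |\omega(\psi P) - \omega^{\flat}(P)|_v \leq
  \varepsilon^T \rho_v(P)^{\nu}.
\end{equation}

Suppose that the proposition is false.  Then there are reduced
monomials $\omega_1, \dots, \omega_\mu$ of level $n$, and points $P_1,
\dots, P_\mu \in V$ with $h_{n+dk}(P_j) \leq b$, such that
\[
  \Delta \assign \det \bigl( \omega_i(\psi P_j) \bigr) \neq 0.
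\]
Write the $j$-th column as the sum of $(\omega_i^{\flat}(P_j))_i$ and
an error column, and expand by multilinearity.  The matrix
$(\omega_i^{\flat}(P_j))$ has rank at most $\mu/2$ by \eqref{E:half},
so every non-zero term contains at least $\mu/2$ error columns.  By
\eqref{E:approx},
\[
  |\Delta|_v \leq \varepsilon^{T\mu/2} \prod_j \rho_v(P_j)^{\nu},
  \qquad v \mid \pp.
\]
At the other places we use \eqref{E:trivial}.  The product formula and
(iii) then give
\[
  0 = \sum_v \log |\Delta|_v \leq \mu\nu(b+4) -
  \frac{\mu\, T k \log p}{2\,[L:K]},
\]
which contradicts \eqref{E:T}.
\end{proof}

\section{Small points on subvarieties} \label{S:small}

In this section we prove Theorems~\ref{T:poly} and~\ref{T:sharp}.  To
verify condition (i) of Proposition~\ref{P:det} we need to control the
torsion points in the stabilizer of a variety.  Fix a good place $w$ of
$\Kb$, lying over a prime $\qq \in A$, and let $\Gamma \subseteq E$ be
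the module of torsion points of order prime to $\qq$.  The next lemma
adapts E.~Hrushovski's use of a Frobenius element \cite{hru}, in the
geometric form given by R.~Pink and D.~Roessler \cite{piro}.

\begin{lemma} \label{L:stab}
  If $S \subseteq E$ is a closed subgroup defined in degree $\delta$,
  then the Zariski closure $B$ of $S \cap \Gamma$ has degree at most
  $(2\delta)^c$.  Its identity component is special.
\end{lemma}

\begin{proof}
  The second assertion is clear.  Let $\FF_{p^f}$ be the residue field
  of $L$ at $w$, and let $\pi \assign \tau^f$.  Let $R$ be the
  commutative subring of $\Mat_d(\FF_{p^f}\{\tau\})$ generated by $\pi$
  and the reduction of $\Phi(t)$.  The whole matrix ring is finite and
  free over $\FF_p[\pi]$, so $R$ is too.  Moreover $R$ acts faithfully
  on $\FF_{p^f}\{\tau\}^d$, which is finitely generated over $A$
  because $w$ is good.  Hence $R$ is finite over $A$.  Its $A$-torsion
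  is a finite ideal and therefore vanishes.  Choosing an $A$-basis of
  $R$ that contains $1$, we identify
\[
  E_R \assign \Hom_A(R,E)
\]
with a power $E^s$.  Then $R$ acts on $E_R$ by endomorphisms defined
over $L$, and evaluation at $1$ is a coordinate projection $\pr\colon
E_R \to E$.

Reduction at $w$ is defined on $\Gamma$ by Lemma~\ref{L:heights}(b).
It is injective there, because $d\Phi(a)$ is invertible modulo $w$ for
$a$ prime to $\qq$.  Let $\sigma \in \Aut(\Kb/L)$ be a Frobenius
element at $w$.  Through reduction, $\Gamma$ becomes an $R$-module on
which $\pi$ acts as $\sigma$.  For $P \in \Gamma$, let $\iota(P) \in
E_R$ be the map $\rho \mapsto \rho P$.  Then $\pr \iota(P) = P$ and
$\pi\iota(P) = \sigma\iota(P)$.  It follows that all of the subgroups
\[
  S_0 \assign \pr^{-1}(S), \qquad
  S_{j+1} \assign S_j \cap \pi^{-1}(\sigma S_j)
\]
contain $\iota(S \cap \Gamma)$.  Choose $j \leq ds$ with $\dim S_{j+1}
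= \dim S_j$.  The group $S_j$ is defined in degree $c\delta$, and $B
\subseteq \pr(S_j)$.

Let $H \assign S_j^0$.  Then $\pi H \subseteq \sigma H$.  Since
$\sigma^i H = H$ for some $i \geq 1$, the group $H$ is stable under
$\varpi \assign \pi^i$.  As $R$ is finite over $\FF_p[\varpi]$, the
module $M(E_R)$ is finitely generated over $\Kb[\varpi]$, and so is its
quotient $M(H)$.  For all but finitely many irreducible $g$, the
element $g(\varpi)$ is invertible in $R/\qq R$.  The finite ring
$R/g(\varpi)R$ is then killed by an element of $A$ prime to $\qq$, so
$\ker g(\varpi) \subseteq \Gamma^s$.  By Lemma~\ref{L:dense}, $H \cap
\Gamma^s$ is dense in $H$, whence $\pr(H) \subseteq B$.  Thus $B$ is a
union of components of $\pr(S_j)$, and $\deg B \leq (c\delta)^{ds}$.
\end{proof}

\begin{proposition} \label{P:general}
  Let $b > 0$.  Let $V \subseteq E$ be an irreducible closed subvariety
  of degree at most $\delta$ that is not a translate of a special
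  subgroup.  Then some polynomial of degree at most $(2\delta)^c$ does
  not vanish on $V$, but vanishes at all $P \in V$ with $h_n(P) \leq
  b$, where $n = \lceil c \log 2\delta \rceil$.
\end{proposition}

\begin{proof}
  The stabilizer $S = \bigcap_{x \in V}(V - x)$ of $V$ is defined in
  degree $\delta$.  Let $B$ be the closure of $S \cap \Gamma$.  By
  Lemma~\ref{L:stab}, $\deg B \leq \delta_1$ for some $\delta_1$ with
  $\delta \leq \delta_1 \leq (2\delta)^c$.  Since $B^0$ is special, the
  hypothesis implies that $\dim B < \dim V$.

  Let $e$ be the codimension of $B$, and let $J$ be the space of
  additive polynomials of degree at most $\delta_1$ that vanish on $B$.
  We claim that $J$ contains $e$ elements with independent linear
  parts.  Number the coordinates so that $x' = (x_{e+1}, \dots, x_d)$
  is \'etale on $B$.  For $l \leq e$, let $U$ be the image under $x_l$
  of the kernel of $x'$ on $B$.  The additive polynomial $\prod_{a \in
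    U}(x_l - a)$ vanishes on this kernel, so on $B$ it equals
  $g_l(x')$ for some additive $g_l$.  Then
\[
  \prod_{a \in U}(x_l - a) - g_l(x')
\]
has a non-zero linear term in $x_l$.  It is a reduced equation for the
projection of $B$ to the coordinates $(x_l,x')$, so its degree is at
most $\deg B$.  This proves the claim.

The space $J$ is defined by linear equations in at most $d(1 + \log_p
\delta_1)$ unknowns, which express vanishing at the points of $S \cap
\Gamma$.  By Lemma~\ref{L:heights}(b), each equation has height at
most $c\delta_1$.  By Cramer's rule, $J$ has a basis whose coefficient
vectors have height at most $(2\delta)^c$.  Choose $z_1, \dots, z_e$
from this basis with independent linear parts, and complete them with
suitable coordinate functions $z_{e+1}, \dots, z_d$.  Then
\[
  \sum_v \beta_v \leq (2\delta)^c.
\]

Let $k \assign \lceil c' \log 2\delta \rceil$, with $c' \geq 1$, and
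let $Q$ be the least power of $p$ with $Q \geq c_1(k + \log
\delta_1)^d$.  Then $Q \leq ck^d$, with $c$ independent of $c'$.  There
are at least $p^k/2k$ primes of degree $k$.  If $c'$ is large enough,
then $Q \leq p^k$, and the number of good primes $\pp \neq \qq$ of
degree $k$ exceeds $Q^2 \sum_v \beta_v$.  One of these primes satisfies
condition (iii) of Proposition~\ref{P:det}.  Since $\ker \Phi(\pp^d)
\subseteq \Gamma$, an element $\xi$ of this kernel outside $B$ is also
outside $S$.  Thus $V + \xi \neq V$, and condition (i) holds.  The
result now follows from Proposition~\ref{P:det}, with $\delta_1$ in
place of $\delta$, and Lemma~\ref{L:filt}(d).
\end{proof}

\begin{proposition} \label{P:pure}
  Suppose that $E$ is pure.  Let $V$ be an irreducible component of a
  subvariety of $E$ defined in degree $\delta$.  Assume that $\dim V >
  0$ and that $V$ is not stable under translation by a non-zero special
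  subgroup.  Then some polynomial of degree at most $\delta(\log
  3\delta)^c$ does not vanish on $V$, but vanishes at all $P \in V$
  with $\hh(P) \leq \delta^{-1}(\log 3\delta)^{-c}$.
\end{proposition}

\begin{proof}
  By Lemma~\ref{L:heights}(a), there is a $b$ depending only on $E$
  such that
\begin{equation} \label{E:canon}
  \hh(P) \leq \lambda^{-j} \quad \Longrightarrow \quad
  h_{uj}(P) \leq b, \qquad j \geq 0.
\end{equation}
We will apply Proposition~\ref{P:det} with this $b$, with $B = 0$, and
with $z = x$.

Let $I$ be the space of polynomials of degree at most $\delta$
vanishing on $V$, and let $X'$ be its zero set.  Then $V$ is a
component of $X'$.  The stabilizer $S$ of $X'$ is defined in degree
$\delta$, and $S^0$ stabilizes $V$.  By hypothesis and
Lemma~\ref{L:stab}, $S \cap \Gamma$ is finite, of order at most
$(2\delta)^c$.  The sum of the groups $S \cap \ker \Phi(\pp^d)$, for
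$\pp \neq \qq$, is direct.  Hence at most $c \log 2\delta$ of them are
non-zero.

Let $k$ be the least integer with $p^k \geq (\log 3\delta)^{c'}$, and
put $Q \assign p^k$.  If $c'$ is large enough, condition (ii) holds,
and there is a good prime $\pp$ of degree $k$ with $S \cap \ker
\Phi(\pp^d) = 0$.  Condition (iii) is trivial.  To check (i), let $I'$
be the space of polynomials of degree at most $\delta$ vanishing on $V
+ \xi$.  It is a translate of $I$ and has the same dimension.  If $I'
\subseteq I$, then $I' = I$, so $X' + \xi = X'$ and $\xi \in S$.

Proposition~\ref{P:det} now provides a polynomial $f \circ \psi$.  By
the last assertion of Lemma~\ref{L:filt}, its degree is at most $cD
\deg \psi \leq \delta (\log 3\delta)^c$.  For $j \assign \lceil
(n+dk)/u \rceil$ we have
\[
  \lambda^j \leq \lambda\, p^{(n+dk)/\gamma} \leq \delta (\log 3\delta)^c,
\]
so by \eqref{E:canon} it vanishes at the required points.
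\end{proof}

It remains to iterate.  We use the descent of Amoroso and Viada
\cite{av}, in the following form.

\begin{lemma} \label{L:descent}
  Let $\delta_0 \leq \delta_1 \leq \dots \leq \delta_{d+1}$, let $X
  \subseteq E$ be defined in degree $\delta_0$, and let $\Sigma
  \subseteq X$.  Suppose that certain irreducible closed subvarieties
  of $E$ are designated as exceptional.  Suppose that whenever $0 \leq
  j \leq d$ and $V$ is a non-exceptional component of a variety defined
  in degree $\delta_j$, some polynomial of degree at most
  $\delta_{j+1}$ vanishes on $V \cap \Sigma$ but not on $V$.  Then
  $\Sigma$ is covered by at most $\delta_{d+1}^d$ exceptional
  subvarieties of $X$.
\end{lemma}

\begin{proof}
  Let $W \subseteq E$ be closed and irreducible.  Suppose that every
  polynomial of degree at most $\delta_{d+1}$ vanishing on $W \cap
  \Sigma$ vanishes on $W$.  We claim that $W$ lies in an exceptional
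  subvariety of $X$.

  Certainly $W \subseteq X$.  Let $X_j \subseteq X$ be the zero set of
  the polynomials of degree at most $\delta_j$ that vanish on $W$, and
  let $s_j$ be the largest dimension of a component of $X_j$ containing
  $W$.  The $s_j$ are non-increasing, so $s_j = s_{j+1}$ for some $j
  \leq d$.  Then $X_j$ and $X_{j+1}$ have a common component $V
  \supseteq W$.  If $V$ were not exceptional, the polynomial provided
  by the hypothesis would vanish on $W \cap \Sigma$, hence on $W$, and
  hence on $X_{j+1} \supseteq V$.  This contradiction proves the claim.

  Now start with the list consisting of $E$ alone.  If a member $W$ of
  the list lies in no exceptional subvariety of $X$, choose a
  polynomial $f$ of degree at most $\delta_{d+1}$ vanishing on $W \cap
  \Sigma$ but not on $W$, and replace $W$ by the components of $W \cap
  \{f = 0\}$.  The list always covers $\Sigma$, and the process
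  terminates.  By B\'ezout's inequality the sum $\sum_W
  \delta_{d+1}^{\dim W} \deg W$ never increases, so the final list has
  at most $\delta_{d+1}^d$ members.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:poly}]
  By Lemma~\ref{L:heights}(a) there is a $b'$ such that $h_{n_0} \leq
  b'$ on $E(n,b)$ whenever $n \geq n_0$.  Let $c \geq 1$ be the
  constant of Proposition~\ref{P:general} for $b'$, and put
\[
  \delta_0 \assign \delta, \qquad
  \delta_{j+1} \assign (2\delta_j^d)^c, \qquad
  n_0 \assign \lceil \log \delta_{d+1} \rceil.
\]
Take the exceptional varieties to be the translates of special
subgroups, and let $\Sigma \assign \{ P \in X : h_{n_0}(P) \leq b' \}$.
A component of a variety defined in degree $\delta_j$ has degree at
most $\delta_j^d$, so Lemma~\ref{L:descent} applies.  Since
$\delta_{d+1}$ is bounded by a fixed power of $2\delta$, the theorem
follows.
\end{proof}

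\begin{proof}[Proof of Theorem~\ref{T:sharp}]
  Put $\delta_0 \assign \delta$ and $\delta_{j+1} \assign \delta_j
  (\log 3\delta_j)^c$, with $c$ as in Proposition~\ref{P:pure}.  Then
  $\delta_{d+1} \leq \delta(\log 3\delta)^{c'}$ for a constant $c'$.
  Take the exceptional varieties to be the points and the varieties
  stable under a non-zero special subgroup.  Lemma~\ref{L:descent}
  applies to $\Sigma \assign \{ P \in X^{\circ} : \hh(P) \leq
  1/\delta_{d+1} \}$.  An exceptional subvariety of $X$ that meets
  $X^{\circ}$ is a point, so $\#\Sigma \leq \delta_{d+1}^d$.
\end{proof}

\section{Torsion cosets} \label{S:cosets}

For Theorem~\ref{T:Bog} we must still show that a coset $x + B$ with
dense small points contains a torsion point.  For an abelian variety
one would pass to the quotient by $B$.  Here $E/B$ need not inherit an
action of $t$, and we argue instead with the heights of the equations
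of the coset.

For a subspace $W \subseteq \Kb^N$, let $\hgt(W) \geq 0$ be the
projective height of its Pl\"ucker coordinates.  As for number fields
\cite[Ch.~I]{sch}, we have $\hgt(W) = \hgt(W^{\perp})$ and
\begin{equation} \label{E:submod}
  \hgt(W \cap W') + \hgt(W + W') \leq \hgt(W) + \hgt(W').
\end{equation}
Indeed, up to normalization $-\hgt(W)$ is the degree of the subbundle
that $W$ defines in a trivial vector bundle on a curve.  Degrees are
additive in exact sequences and do not decrease under saturation.

Put $\Mt_n \assign \Kb \oplus M_n$, with the basis consisting of $1$
and the $m_{ij}$.  If $Z \subseteq E$ is a coset of a closed subgroup,
let $I_n(Z) \subseteq \Mt_n$ be the subspace of functions that vanish
on $Z$.  We call $Z$ \emph{moderate} if
\[
  \hgt(I_n(Z)) = O(n), \qquad n \to \infty.
\]
In this section constants may depend on all of the data except $n$.

\begin{lemma} \label{L:moderate}
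Moderate cosets have the following properties.
\begin{enumerate}
\item[(a)] A point is moderate if and only if it is torsion.  A coset
  $Z$ is moderate if there is a $b$ such that $\{ P \in Z : h_n(P) \leq
  b \}$ is dense in $Z$ for every $n$.
\item[(b)] Products of moderate cosets are moderate, and so are their
  images under morphisms of abelian $t$-modules.  A moderate coset of
  $E$ that lies in a sub-$t$-module $E_1$ is moderate in $E_1$.
\item[(c)] If $Z_1$ and $Z_2$ are moderate, then so is every
  irreducible component of $Z_1 \cap Z_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
  (a) Evaluation at $P$ is a linear form on $\Mt_n$ of height
  $h_n(P)$.  The first assertion thus follows from
  Lemma~\ref{L:heights}.  Under the hypothesis of the second,
  $I_n(Z)^{\perp}$ is spanned by at most $rn+1$ such forms, each of
  height at most $b$.

  (b) For products, $I_n(Z_1 \times Z_2) = I_n(Z_1) + I_n(Z_2)$, and we
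  use \eqref{E:submod}.  Next let $\varphi\colon M' \to M$ be any
  linear map of finite free $\Kb[t]$-modules with chosen bases.
  Extended by the identity on constants, it maps $\Mt'_n$ to
  $\Mt_{n+c}$.  The graph of this map is spanned by $O(n)$ vectors of
  bounded height.  The inverse image of a subspace $W \subseteq
  \Mt_{n+c}$ is obtained by intersecting the graph with $\Mt'_n \oplus
  W$ and then adding $0 \oplus \Mt_{n+c}$.  So \eqref{E:submod} gives
\[
  \hgt(\varphi^{-1}W) \leq \hgt(W) + O(n).
\]
For the image under a morphism, take $\varphi$ to be the pull-back of
additive polynomials.  (In particular, moderation does not depend on
the basis of $M$.)  For the last assertion, take $\varphi$ to be a
$\Kb[t]$-linear section of the surjection $M(E) \to M(E_1)$.

(c) Let $Z$ be a component of $Z_1 \cap Z_2$, and let $P \in Z$.  The
map $f \mapsto f - f(P)$ identifies $M$ with the functions in $\Kb
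\oplus M$ that vanish at $P$, compatibly with $\tau$.  The functions
vanishing on $Z_i$ then form a $\Kb\{\tau\}$-submodule $J_i$.  Put $J
\assign J_1 + J_2$.  By the remarks at the beginning of
\S\ref{S:heights}, the functions vanishing on $Z$ form a space $J + U$,
with $U$ of finite dimension.

Let $J^{\leq s}$ be the part of $J$ of $\tau$-degree at most $s$.  The
map $\tau$ embeds $J^{\leq s}/J^{\leq s-1}$ in $J^{\leq s+1}/J^{\leq
  s}$, and these quotients have dimension at most $d$.  Hence $J^{\leq
  s+1} = J^{\leq s} + \tau J^{\leq s}$ for all large $s$.  It follows
that
\[
  J^{\leq s} \subseteq J_1^{\leq s+c} + J_2^{\leq s+c}
\]
for all $s$.  In view of \eqref{E:compare}, there is an integer $c'$
such that, for all large $n$,
\[
  I_n(Z) = \Bigl( \bigl( I_{c'n}(Z_1) + I_{c'n}(Z_2) \bigr) \cap \Mt_n
  \Bigr) + U.
\]
By \eqref{E:submod}, this space has height $O(n)$.
\end{proof}

By part (b), sums and differences of moderate cosets are moderate.  By
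part (a) and Lemmas~\ref{L:heights}(b) and~\ref{L:dense}, every
sub-$t$-module is moderate.  Here a sub-$t$-module means a connected
closed subgroup stable under $\Phi(t)$.  It is again abelian, and so is
the quotient by it.

\begin{proposition} \label{P:torsion}
Every moderate coset $Z \subseteq E$ contains a torsion point.
\end{proposition}

\begin{proof}
  We use induction on $\dim E$.  By Lemma~\ref{L:moderate}(c) we may
  assume that $Z$ is irreducible.

  Suppose first that $E$ has a sub-$t$-module $E_1$ other than $0$ and
  $E$.  The image of $Z$ in $E/E_1$ contains a torsion point by
  induction.  Since $E_1$ is a divisible $A$-module, this point lifts
  to a torsion point $\xi \in E$.  The intersection $(Z - \xi) \cap
  E_1$ is non-empty, and its components are moderate in $E_1$.  By
  induction it contains a torsion point, and hence so does $Z$.

  Suppose now that $E \neq 0$ has no such submodule.  Let $B \assign Z
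  - Z$, which is a connected moderate subgroup.  Let $B_0$ be a
  non-zero connected moderate subgroup of $E$ of least dimension.  The
  groups $B_i \assign \Phi(t^i)B_0$ are connected and moderate, and
  they have the same dimension.  Their sum is a non-zero
  sub-$t$-module, so it is $E$.

  Let $B'$ be maximal among the sums of some of the $B_i$, including
  the empty sum, for which $B \cap B'$ is finite.  If some $B_i$ were
  not contained in $B + B'$, then the identity component of $B_i \cap
  (B + B')$ would be moderate and of smaller dimension than $B_0$,
  hence zero.  Then $B \cap (B' + B_i)$ would be finite, contrary to
  the choice of $B'$.  Thus $B + B' = E$, and $Z \cap B'$ is finite and
  non-empty.  Its points are moderate and therefore torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Bog}]
  Choose $b'$ such that $h_n \leq b'$ on $E(n,b)$ for all $n$.  The
  sets $\Sigma_n \assign \{ P \in X : h_n(P) \leq b' \}$ decrease with
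  $n$, so for large $n$ they all have the same closure $Y \subseteq X$.
  Let $Z$ be an irreducible component of $Y$.  Then $Z \cap \Sigma_n$
  is dense in $Z$ for every $n$.  By Proposition~\ref{P:general}, $Z$
  is a translate of a special subgroup.  It is moderate by
  Lemma~\ref{L:moderate}(a), so it is a torsion coset by
  Proposition~\ref{P:torsion}.
\end{proof}

\section{Families of extensions} \label{S:ext}

In this section we return to arbitrary $q$ and to the groups of
extensions mentioned in \S\ref{S:intro}.

\begin{proof}[Proof of Corollary~\ref{C:Ext}]
  By \cite[Thms.~1.1, 1.2]{pr}, $F$ is isomorphic to $\wedge^d E$ in
  the first case and to $C^{\otimes d}$ in the second.  It is therefore
  pure and uniformizable \cite{and}, of dimension $d$, and its rank $r$
  is $d+1$ or $1$ respectively.  In the first case $t$ acts on $\Lie F$
  as a scalar \cite[\S 3]{pr}, and we put $i \assign 1$.  In the second
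  case we let $i \geq d$ be a power of $p$.  In both cases $t^i$ acts
  on $\Lie F$ as a scalar, and $d$ is prime to $ir$.

  Let $B \neq 0$ be a special subgroup of $F$.  By Saettone's theorem
  \cite[Thm.~A]{sae}, recalled in \S\ref{S:intro}, $B$ is stable under
  $\FF_q[t^i]$.  Over this ring $F$ is pure of weight $d/ir$, and its
  submodule $B$ is pure of the same weight \cite[\S 1.10]{and}.  The
  weight is the dimension divided by the rank, so $d$ divides $\dim B$,
  and $B = F$.  Thus $X^{\circ} = X$ for every proper closed subvariety
  $X$, and Theorem~\ref{T:sharp} applies.  The extensions that split
  after pull-back by a non-zero element of $\FF_q[t]$ are the torsion
  points of $F$ \cite[\S 2]{pr}, and these have canonical height zero.
\end{proof}

\begin{example} \label{Ex:sharp}
  Let $E$ be pure, and put $\varphi \assign \Phi(t^{uj})$.  The kernel
  of $\varphi$ is defined in degree $\delta = \lambda^j$ and consists
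  of $\delta^d$ points of canonical height zero.  So the bound on the
  number of points in Theorem~\ref{T:sharp} is optimal up to the
  logarithm.

  Next let $d \geq 2$, and fix an irreducible curve $X_0 \subseteq E$
  that is not a coset.  It has infinitely many points of bounded
  height.  The curve $X \assign \varphi^{-1}(X_0)$ is defined in degree
  $\delta = \lambda^j \deg X_0$, satisfies $X^{\circ} = X$, and has
  infinitely many points with $\hh = O(1/\delta)$.  So the bound on the
  height is also optimal up to the logarithm.
\end{example}

\begin{remark}
  An extension of abelian $t$-modules is abelian.
  Theorems~\ref{T:Bog} and~\ref{T:poly} thus apply also to the middle
  terms of the extensions in Corollary~\ref{C:Ext}.  For extensions of
  a Drinfeld module by $C$, this gives the analogue of the theorem of
  David and Philippon on semi-abelian varieties \cite{dp00}.
\end{remark}

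\begin{remark}
  Let $A$ be the ring of functions on a curve over $\FF_q$ that are
  regular away from one point.  An abelian Anderson $A$-module of
  generic characteristic over a global field is an abelian $t$-module
  for any non-constant $t \in A$, with the same torsion points.  All
  three theorems therefore hold for these modules.  The hypothesis of
  generic characteristic cannot be dropped: if $t$ acts on $\Ga^2$ by
  $\tau$, then every curve defined over $\FF_q$ has dense torsion.
\end{remark}

\begin{remark}
  Our constants depend on $E$, and we do not know whether the
  logarithms in Theorem~\ref{T:sharp} can be removed.  The proof of
  Lemma~\ref{L:rank} uses $\dim V > 0$ in an essential way.  In
  particular, the method gives no lower bound for the height of an
  individual point, so it does not address the Lehmer problem of
  \cite{den2}.
\end{remark}

\end{document}
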